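\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbb{R}Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\fd}{\D^{\mathrm{fd}}}
\newcommand{\Hc}{\mathcal{H}^d_A}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\rr}{\mathfrak{r}}

\theoremstyle{plain}
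\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rema}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\title[On the Tame--Wild Dichotomy for Triangulated Categories]{On the Tame--Wild Dichotomy for Extended Hearts and Hom-Finite Triangulated Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Hom-finite, idempotent complete, algebraic triangulated category over an algebraically closed field is either tame or wild, and that the same holds for its constructible extension-closed subcategories. This covers extended hearts of proper connective dg algebras, perfect derived categories of arbitrary proper dg algebras, and singularity categories of isolated Gorenstein singularities of any dimension. We also extend Crawley-Boevey's theorem on homogeneous tubes to this setting.
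\end{abstract}

\maketitle

\section{Introduction}

Throughout, $k$ is an algebraically closed field of any characteristic, and $\A$ is a small dg category over $k$ for which every space $H^i\A(a,a')$ is finite dimensional. This cohomology may be non-zero in infinitely many degrees of either sign. We write $\D\coloneqq\D(\A)$ for the derived category and $\T\coloneqq\per(\A)$ for the perfect derived category. Every essentially small, Hom-finite, idempotent complete, algebraic triangulated category over $k$ is of this form, see \cite{Kel06}. An extension-closed subcategory of $\T$ is extriangulated in the sense of \cite{NP19}, with $\EE(Z,Y)=\Hom(Z,Y[1])$. Our motivating example is the \emph{extended heart}
\[\Hc\coloneqq\{M\in\fd(A)\colon H^i(M)=0\text{ unless }-d<i\leq 0\}\]
of a proper connective dg algebra $A$, where $\fd(A)$ consists of the dg modules with finite-dimensional total cohomology.

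All varieties below are affine, reduced and irreducible unless stated otherwise, and their points are closed points. Tensor products of complexes are derived. \emph{Almost all} means all but finitely many, objects being counted up to isomorphism. For a $k$-algebra $R$ put $\T_R\coloneqq\per(\A\otimes R)$. A \emph{family} over a variety $S=\Spec R$ is an object $X\in\T_R$, and its \emph{fibre} at $s\in S$ is $X_s\coloneqq X\otimes_Rk(s)\in\T$. We call $X$ \emph{moving} if no indecomposable object is a direct summand of $X_s$ for infinitely many $s$. A class of objects of $\T$ is \emph{bounded} if there are $G\in\T$ and $n\geq 1$ such that each of its members is a direct summand of an object of $G*\cdots*G$ ($n$ factors), where $*$ denotes the formation of extensions.

\begin{definition}
A full subcategory $\E\subseteq\T$ is \emph{constructible} if it is closed under extensions and direct summands and if, for every family $X$ over a variety $S$, the set $\{s\in S\colon X_s\in\E\}$ is constructible. A \emph{family in $\E$} is a family whose fibres all lie in $\E$. Such a subcategory is
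\begin{enumerate}
\item \emph{tame} if, for every bounded class $\B\subseteq\E$, there are finitely many families in $\E$ over curves whose fibres include almost all indecomposable objects of $\B$;
\item \emph{wild} if there is $W\in\T_{k\langle a,b\rangle}$ such that $V\mapsto W\otimes_{k\langle a,b\rangle}V$ sends finite-dimensional $k\langle a,b\rangle$-modules to $\E$, indecomposable ones to indecomposable objects, and non-isomorphic ones to non-isomorphic objects.
\end{enumerate}
\end{definition}

In particular $\T$ is a constructible subcategory of itself. Categories with finitely many indecomposable objects count as tame.

For the module category of a finite-dimensional algebra, the dichotomy between tame and wild is Drozd's theorem \cite{Dro80}. Crawley-Boevey \cite{CB88} added that, in the tame case, almost all indecomposable modules of each dimension lie in homogeneous tubes. For derived categories of finite-dimensional algebras, the dichotomy is due to Bekkert and Drozd \cite{BD03}, and Bautista \cite{Bau07} obtained the corresponding statement on the Auslander--Reiten translation. Drozd and Greuel \cite{DG92} proved the dichotomy for Cohen--Macaulay modules in Krull dimension one. These results come from the reduction algorithm for bocses, which needs a presentation of the objects as representations of a matrix problem. No such presentation is at hand in a general triangulated category. In geometry, representation types have instead been determined class by class, see for instance \cite{DG01,DGK03,CL11,FP21}.

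For extended hearts, Mochizuki and Plogmann \cite{MP25} constructed almost-split conflations and proved a first Brauer--Thrall theorem, and Mochizuki \cite{Moc26} established an Auslander correspondence. This leaves the question of what the indecomposable objects look like when there are infinitely many of them. We answer it by the following two theorems, which require neither a $t$-structure nor projective objects.

\begin{theorem}\label{Main}
Let $\E\subseteq\T$ be a constructible subcategory. Then $\E$ is either tame or wild, and not both. More precisely, the following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\E$ is not tame.
\item There is a moving family of indecomposable objects of $\E$ over a surface.
\item $\E$ is wild.
\item There are $Y,Z\in\E$ and $\delta_0,\delta_1,\delta_2\in\EE(Z,Y)$ with the following property. For a finite-dimensional $k\langle a,b\rangle$-module $V$, let $W_V$ be the middle term of
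\[\delta_0\otimes 1+\delta_1\otimes a+\delta_2\otimes b\in\EE(Z\otimes V,Y\otimes V).\]
Then $W_V$ is indecomposable if $V$ is, and $W_V\cong W_{V'}$ implies $V\cong V'$.
\end{enumerate}
\end{theorem}

A \emph{homogeneous tube} is a component of the Auslander--Reiten quiver with vertices $J_1,J_2,\dots$ and almost-split conflations $J_m\to J_{m-1}\oplus J_{m+1}\to J_m\dashrightarrow$, where $J_0=0$.

\begin{theorem}\label{TubeTheorem}
Let $\E\subseteq\T$ be constructible and tame. Assume that $\E$ has almost-split conflations and that the Auslander--Reiten translation $\tau$ sends bounded classes to bounded classes. Then almost all indecomposable objects in any bounded class of $\E$ lie in homogeneous tubes.
\end{theorem}

\begin{coro}\label{Hearts}
Let $A$ be a proper connective dg algebra and $d\geq1$. Then $\Hc$ is either tame or wild, and not both; its bounded classes are those on which $\dim_kH^*$ is bounded. If $A\in\Hc$ and $\Hc$ is tame, then for every $b$ almost all indecomposable $M\in\Hc$ with $\dim_kH^*(M)\leq b$ lie in homogeneous tubes.
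\end{coro}

\begin{proof}
The category $\T=\fd(A)$ is algebraic, Hom-finite and idempotent complete, cf.\ \cite[proof of Cor.~1.3]{MP25}. By Lemma~\ref{Bounded}, the fibres of a family have cohomology in a fixed finite range of degrees. As $H^i=\Hom(A,-[i])$, Remark~\ref{Constructible} shows that $\Hc$ is constructible. An object $M\in\Hc$ is an iterated extension of $\dim_kH^*(M)$ shifted simple $H^0(A)$-modules or fewer, which gives the description of bounded classes.

If $A\in\Hc$, almost-split conflations exist by \cite[Cor.~1.3]{MP25}. By the construction given there, $\tau M$ is a summand of a truncation of $\nu P[-1]$, where $\nu$ is the Nakayama functor and $P$ is assembled from the derived projective covers of $M$ and of its first $d$ syzygies \cite[Lem.~2.7]{MP25}. Hence $\dim_kH^*(\tau M)$ is bounded in terms of $\dim_kH^*(M)$, and both theorems apply.
\end{proof}

Further applications, to non-connective dg algebras, coherent sheaves and singularity categories, are given in Section~\ref{Examples}.

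The proofs do not use bocses. Their main ingredient is a ring attached to a one-parameter family. Let $R=k[x,g^{-1}]$ with $0\neq g\in k[x]$, and let $X\in\T_R$. We view $X$ as an object of $\D$ equipped with an endomorphism $x$, and we let $t(e)\coloneqq xe-ex$ for $e\in E\coloneqq\End_\D(X)$. Define
\[\Lambda\coloneqq\bigcup_n\ker(t^n)\subseteq E,\qquad I\coloneqq\bigcap_nt^n\Lambda,\qquad T\coloneqq\Lambda/I.\]
For a point $c\in\Spec R$ put $u\coloneqq x-c$, and for $Z\in\T$ put
\[\Psi_c(Z)\coloneqq\{w\in\Hom_\D(Z,X[1])\colon u^mw=0\text{ for }m\gg0\}.\]
Here and below, shifts of morphisms are omitted from the notation. The $R$-module $\Hom_\D(Z,X[1])$ is finitely generated. So $\Psi_c(Z)$ is finite dimensional, and for fixed $Z$ it vanishes for almost all $c$.

\begin{theorem}\label{Realisation}
Let $X\in\T_R$ be moving. After shrinking $\Spec R$, the following holds. The quotient $T$ is a ring which is free of finite rank as a left and as a right $R$-module and is annihilated by a power of $t$. For every point $c$, the contravariant functor $\Psi=\Psi_c$ takes values in left $T$-modules. Moreover, there is a full additive subcategory $\C_c\subseteq\T$ containing $X_c$, closed under summands and consisting of summands of iterated self-extensions of $X_c$, with the following properties.
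\begin{enumerate}
\item The restriction of $\Psi$ to $\C_c$ is full and reflects isomorphisms. Its essential image consists of the finite-dimensional $T$-modules of projective dimension at most one on which $u$ is nilpotent.
\item There are linear maps $\rho\colon\Ext^1_T(\Psi Y,\Psi Z)\to\EE(Z,Y)$, natural in $Y\in\C_c$ and $Z\in\T$. The class of $X_c\to X\otimes_RR/u^2\to X_c$ lies in the image of $\rho$.
\item If $Y,Z\in\C_c$, then the middle term $W$ of $\rho(\eta)$ lies in $\C_c$, and $\Psi W$ is isomorphic to the middle term of $\eta$.
\end{enumerate}
\end{theorem}

The dichotomy now depends on whether some $T$ has a non-zero nilpotent ideal. If so, we write down a wild family of $T$-modules and transport it to $\E$. If not, then almost every member of a one-parameter family has a self-extension which behaves like an almost-split conflation. Such an extension is unique up to a scalar, and this leaves no room for a second parameter.

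Studying the endomorphisms of the total object of a family is in the spirit of Crawley-Boevey's work on generic modules \cite{CB91}. Curves in constructible subcategories of module categories, for a different notion of constructibility, are used by Schlegel \cite{Sch25} to prove a first Brauer--Thrall theorem.

\section{Families of Objects}

Let $R$ be a commutative noetherian $k$-algebra and $X,Y\in\T_R$. The complex $\RHom_{\A\otimes R}(X,Y)$ has finitely generated cohomology modules and commutes with base change. Indeed, this is clear for representable modules and follows in general by d\'evissage. We also use the standard fact that objects and morphisms of $\T_R$ \emph{spread out}, that is, are defined over finitely generated subalgebras of $R$. We write $\hom$ for $\dim_k\Hom$.

\begin{lemma}\label{BaseChange}
Let $X,Y$ be families over $S=\Spec R$. After shrinking $S$, the $R$-module $\Hom_{\T_R}(X,Y)$ is free of finite rank and commutes with every base change.
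\end{lemma}

\begin{proof}
Shrink $S$ so that it is smooth and $H^j\RHom(X,Y)$ is free for $0\leq j\leq\dim S+1$. Then apply the Tor spectral sequence, which converges because $R$ has finite global dimension.
\end{proof}

\begin{rema}\label{Constructible}
Given finitely many families over $S$, we can therefore stratify $S$ so that on each stratum the Hom spaces between fibres form trivial vector bundles, with regular composition maps. By Chevalley's theorem, any condition built from equations between composites, Boolean operations, and quantifiers over points and morphisms defines a constructible set. Examples are ``$X_s$ is indecomposable'', ``$X_s\cong Y_s$'' and ``$X_s$ is a summand of $Y_s$''. On the total spaces of these bundles there are universal morphisms, whose cones are families. Likewise, the image of the universal idempotent is a family over each component of the locus of idempotents. Families over different varieties are compared on the product.
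\end{rema}

\begin{lemma}\label{Bounded}
A class of objects is bounded if and only if its members occur among the fibres of finitely many families.
\end{lemma}

\begin{proof}
Bounded classes are stable under finite unions, shifts, extensions and summands. So the objects of $\T_R$ whose fibres form a bounded class make up a thick subcategory, and it contains the representable modules. The converse follows from Remark~\ref{Constructible}, by forming universal extensions and then images of universal idempotents.
\end{proof}

\begin{lemma}\label{Slices}
Let $X$ be a family over $S$ and let $U\subseteq S$ be constructible. There are finitely many smooth locally closed subvarieties $S_j\subseteq U$ such that every $X_s$ with $s\in U$ is isomorphic to a fibre over some $S_j$, and on each $S_j$ every isomorphism class occurs at only finitely many points.
\end{lemma}

\begin{proof}
We use induction on $\dim U$ and may assume that $U$ is a smooth variety. Let $\Delta\subseteq U\times U$ be the constructible set of pairs with isomorphic fibres. If the first projection $\Delta\to U$ has finite fibres over a non-empty affine open set, we take this set as $S_1$ and apply induction to its complement.

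Otherwise $\Delta$ contains a variety $\Delta_0$ of dimension greater than $\dim U$ which dominates the first factor. There is then a regular function $f$ on $U$ such that $(s,s')\mapsto(s,f(s'))$ is a dominant map $\Delta_0\to U\times\mathbb{A}^1$. Its image contains $U_0\times\{c\}$ for some $c\in k$ and some non-empty open set $U_0$. We may thus replace $U$ by $f^{-1}(c)\cup(U\setminus U_0)$, which has smaller dimension.
\end{proof}

\begin{coro}\label{Easy}
In Theorem~\ref{Main} we have \textup{(iv)}$\Rightarrow$\textup{(iii)}$\Rightarrow$\textup{(ii)}$\Leftrightarrow$\textup{(i)}.
\end{coro}

\begin{proof}
Given (iv), let $W$ be the cocone of
\[\delta_0\otimes1+\delta_1\otimes a+\delta_2\otimes b\colon Z\otimes k\langle a,b\rangle\longrightarrow Y[1]\otimes k\langle a,b\rangle.\]
This proves (iii). Given (iii), base change to $k[a,b]$ yields a family as in (ii).

Let $X$ be a family over a surface $S$ as in (ii), and let $Y$ be a family over a variety $S'$ of dimension at most one. The constructible set $\{(s,s')\colon X_s\cong Y_{s'}\}$ has finite fibres over $S'$, so its image in $S$ has dimension at most one. As the fibres of $X$ form a bounded class, $\E$ is not tame. Conversely, suppose that (ii) fails. Cover a bounded class by finitely many families, and apply Lemma~\ref{Slices} to the loci where the fibre is an indecomposable object of $\E$. All $S_j$ must be points or curves, so $\E$ is tame.
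\end{proof}

It remains to prove (ii)$\Rightarrow$(iv). We need two more facts about families.

\begin{lemma}\label{Constant}
Let $Z$ be a family over a curve $\Spec R$. After shrinking the curve, $Z\cong Z'\oplus(Z''\otimes R)$ with $Z'$ moving and $Z''\in\T$.
\end{lemma}

\begin{proof}
Suppose that an indecomposable $Y$ is a summand of infinitely many fibres. By Lemma~\ref{BaseChange}, after shrinking, some factorisation $Y\to Z_s\to Y$ of the identity lifts to $Y\otimes R\to Z\to Y\otimes R$. The composite lies in $\End(Y)\otimes R$ and is invertible near $s$, so $Y\otimes R$ splits off there. This lowers the generic rank of $\End(Z)$, hence the process stops.
\end{proof}

Let $X$ be a family over a smooth variety $S$. Base change along a tangent vector at $s$ gives a self-extension of $X_s$. This defines the linear \emph{Kodaira--Spencer map} $\kappa_s$ from the tangent space at $s$ to $\EE(X_s,X_s)$. It is the fibre of a map
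\[\kappa_X\colon\Der_k(R)\longrightarrow\Hom_{\T_R}(X,X[1]),\]
which makes sense for any commutative $R$ and is computed as follows. Take $X$ semi-free, so that $X=X^\#\otimes R$ as a graded module, with differential $d_X$. Then $\kappa_X(\partial)$ is the class of $[1\otimes\partial,d_X]$. Subtracting a null-homotopy from $1\otimes\partial$, we see that $\kappa_X(\partial)=0$ if and only if there is an $\A$-linear chain map $\nabla\colon X\to X$ with
\begin{equation}\label{Connection}
[\nabla,f]=\partial(f)\quad\text{for all }f\in R.
\end{equation}

In positive characteristic, $\kappa_X$ can vanish on a moving family. We correct this by a variant of Cartier descent, cf.\ \cite[Thm.~5.1]{Kat70}.

\begin{prop}\label{Separable}
Let $X$ be a moving family of indecomposable objects over a surface $S$. There is a moving family $X'$ over a smooth surface $S'$ whose fibres occur among those of $X$ and for which all maps $\kappa_s$, $s\in S'$, are injective.
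\end{prop}

\begin{proof}
Let $\Omega$ be an algebraic closure of $k(S)$. The object $X_\Omega$ is indecomposable, since a decomposition would spread out and decompose some fibre. By a \emph{model} we mean a pair $(F,Y)$, where $F\subseteq\Omega$ is the separable closure of a finitely generated extension of $k$ of transcendence degree two, and $Y\in\T_F$ satisfies $Y_\Omega\cong X_\Omega$. Suppose that $\kappa_Y$ is injective for some model. Then $Y$ spreads out to a family $X'$ over a smooth surface $S'$ with all $\kappa_s$ injective. The isomorphism $Y_\Omega\cong X_\Omega$ spreads out over a surface with dominant quasi-finite maps to $S$ and $S'$. After shrinking $S'$, the family $X'$ is as required.

Assume from now on that $\kappa_Y$ is never injective. Let $(F_0,Y_0)$ be the model given by $X$ over the separable closure of $k(S)$. We claim:
\begin{itemize}
\item[$(*)$] There is a $k$-algebra map $\theta\colon F_0\to\Omega[[z]]$, congruent to the inclusion modulo $z$ but different from it on $k(S)$, such that the base changes of $Y_0$ along $\theta$ and along the inclusion are isomorphic modulo $z^n$ for every $n$.
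\end{itemize}
In characteristic zero, choose $\partial\neq0$ and $\nabla$ as in \eqref{Connection}. Then $\theta=\exp(z\partial)$ works, the isomorphisms being induced by $\exp(z\nabla)$.

In characteristic $p$, we first show that every model $(F,Y)$ descends to a model $(F',Y')$ with $F/F'$ purely inseparable of degree $p$. If $\nabla$ satisfies \eqref{Connection} for $\partial$, then $\nabla^p$ does so for $\partial^p$. Hence $\ker\kappa_Y$ is closed under $p$-th powers. It contains a derivation $\partial$ with $\partial^p=0$ and $\partial y=1$ for some $y\in F$. This is clear if $\ker\kappa_Y$ is the whole two-dimensional space $\Der_k(F)$. If it is a line, normalise a generator so that $\partial y=1$; then $\partial^p\in F\partial$ kills $y$ and so vanishes.

Put $F'\coloneqq\ker\partial\supseteq F^p$. Then $[F:F']=p$, and $\sum_{i<p}z^i\partial^i/i!$ identifies $F\otimes_{F'}F$ with $F[z]/z^p$. The operator $\sum_{i<p}z^i\nabla^i/i!$ induces an isomorphism
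\[Y\otimes_{F'}F\cong Y\otimes_FF[z]/z^p\cong Y^{\oplus p}\quad\text{in }\T_F.\]
Let $Y'$ be an indecomposable summand of $Y$ viewed in $\T_{F'}$. Since $F'$ is separably closed, the residue division algebra of $\End(Y')$ is a purely inseparable field extension of $F'$. Therefore $Y'\otimes_{F'}F$ is indecomposable. Being a summand of $Y^{\oplus p}$, it is isomorphic to $Y$.

Repeating this, we descend $Y_0$ along a chain $F_0\supset F_1\supset\cdots$. The completion of $F_0\otimes_k\Omega$ at the kernel of the multiplication map is a power series ring $\Omega[[z_1,z_2]]$. The algebras $F_0\otimes_{F_i}\Omega$ are its quotients by a decreasing chain of ideals $\mathfrak a_i$ of colength $p^i$, and over each of them the two base changes of $Y_0$ agree. The ideal $\mathfrak a=\bigcap\mathfrak a_i$ has infinite colength. So it is killed by a local $\Omega$-algebra map $\Omega[[z_1,z_2]]\to\Omega[[z]]$ which does not kill both variables. By Chevalley's lemma \cite[Ch.~VIII, Thm.~13]{ZS60}, for every $n$ some $\mathfrak a_i$ is contained in $\mathfrak a+(z_1,z_2)^n$. This proves $(*)$.

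Let $Y_1,Y_2\in\T_{\Omega[[z]]}$ be the two base changes in $(*)$. Choose $n$ such that $z^{n-1}$ kills the torsion of $\Hom(Y_1,Y_2[1])$, and take an isomorphism modulo $z^n$. The obstruction to lifting its reduction modulo $z$ to $\Omega[[z]]$ is $z^{n-1}$ times a torsion class, hence zero. Any lift is an isomorphism, by Nakayama's lemma applied to the cohomology of its cone. A non-constant power series is transcendental over $\Omega$. Hence the isomorphism $Y_1\cong Y_2$ spreads out over a variety whose image in $S\times S$ has dimension at least three. This is impossible, because $X$ is moving.
\end{proof}

\section{Proof of Theorem~\ref{Realisation}}

We keep the notation of Theorem~\ref{Realisation}. Put $P\coloneqq R\otimes R$ and $E^i\coloneqq\Hom_\D(X,X[i])$. The first factor of $P$ acts on $E^i$ by precomposition and the second by postcomposition, so that $t$ is the action of $1\otimes x-x\otimes1$. We denote this element by $t$ as well; note that $P/t=R$. Consider the complex of $P$-modules
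\[C\coloneqq\RHom_{\A\otimes R}(X,R\otimes X),\]
where $R\otimes X$ is an $\A\otimes R$-module through its first tensor factor $R$. It is the Hom complex between the two pullbacks of $X$ to $\Spec P$, so its cohomology modules are finitely generated. The natural map
\begin{equation}\label{Kernel}
C\otimes_P\End_k(R)\longrightarrow\RHom_{\A\otimes R}(X,\Hom_k(R,X))=\RHom_\A(X,X)
\end{equation}
is a quasi-isomorphism. To see this, replace the two copies of $X$ by representable modules. The map becomes $\A(a,a')\otimes\End_k(R)\to\Hom_k(R,\A(a,a')\otimes R)$, which is a quasi-isomorphism since each $H^i\A(a,a')$ is finite dimensional.

The localisation of $P$ at $(t)$ is a discrete valuation ring. So there is $h\in P\setminus(t)$ such that, with $P'\coloneqq P[h^{-1}]$, the modules $H^i(C)[h^{-1}]$ for $0\leq i\leq3$ are finite direct sums of modules $P'$ and $P'/t^m$. We now shrink $\Spec R$, once and for all, so that
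\begin{itemize}
\item $h$ is invertible modulo $t$, and
\item $H^1(C)$ is torsion-free over the first factor of $P$.
\end{itemize}
The second condition can be met because the torsion in question is finitely generated over $P$. Fix a point $c$, let $R_c$ be the local ring at $c$, and let $E_c\coloneqq R_c\otimes_RE$ be the localisation for the action by postcomposition.

\begin{lemma}\label{Ring}
The following statements hold.
\begin{enumerate}
\item $\Lambda$ is a subring of $E$, and $I$ is an ideal of $\Lambda$ with $tI=I$. The ring $T$ is free of finite rank over $R$ on both sides and is killed by a power of $t$.
\item The map $\Lambda\to E_c$ induces a bijection $T/Tu^m\to E_c/E_cu^m$ for every $m$.
\item If $e\in E^1$ and $u^me=0=eu^m$ for some $m$, then $e=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L\coloneqq\End_k(R)[h^{-1}]$, and let $L_m$ be the kernel of $t^m$ on $L$. Applying $\Hom_R(-,R)$ to the $R$-split sequence $0\to P\xrightarrow{t}P\to R\to0$ shows that $t$ is surjective on $L$ with kernel $R$. Thus $L_m$ is free of rank $m$ over $R$ on both sides. Moreover, precomposition with $u$ is surjective on $L$, and postcomposition with $u$ is injective.

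As $P'$ has global dimension two, the cohomology of $C\otimes_PL$ in degrees $0$ and $1$ depends only on the truncation of $C[h^{-1}]$ to the degrees $0,\dots,3$. This truncation is the direct sum of its shifted cohomology modules, because these have projective dimension at most one. By \eqref{Kernel} we get an isomorphism of $P$-modules
\begin{equation}\label{Shape}
E[h^{-1}]\cong L^{\oplus r}\oplus L_{m_1}\oplus\cdots\oplus L_{m_q},
\end{equation}
and $E^1[h^{-1}]$ has the same shape. Since $h(c,c)\neq0$, this proves (3).

Inverting $h$ does not affect $t$-power torsion. So \eqref{Shape} identifies $\Lambda$ with $(\bigcup_mL_m)^{\oplus r}\oplus\bigoplus_jL_{m_j}$, and $I$ with the first summand. In particular $tI=I$ and $T\cong\bigoplus_jL_{m_j}$. The module $E_c/E_cu^m$ is the localisation of $E/Eu^m$ at $(c,c)$, so (2) follows from \eqref{Shape} and $Lu=L$.

Finally, $t$ is a derivation of $E$, so $\Lambda$ is a subring. We show $\lambda I\subseteq I$ by induction on the least $n$ with $t^n\lambda=0$. For $i\in I$ we have $\lambda\,t(i)=t(\lambda i)-t(\lambda)i\in t(\lambda I+I)$. Hence $\lambda I+I$ is contained in its own image under $t$, and therefore in $I$. Symmetrically, $I\lambda\subseteq I$.
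\end{proof}

If $t^r\lambda=0$, the binomial formula gives
\begin{equation}\label{Ore}
u^{m+r}\lambda\in\Lambda u^m\qquad\text{and}\qquad\lambda u^{m+r}\in u^m\Lambda.
\end{equation}
So $\Psi(Z)$ is a $\Lambda$-submodule of $\Hom(Z,X[1])$. The image of $\Lambda$ in $\End_k\Psi(Z)$ is finite dimensional, hence killed by a power of $t$. As $I=tI$, it follows that $I\Psi(Z)=0$. Thus $\Psi$ takes values in $T$-modules.

\begin{lemma}\label{Small}
Let $e\in E$, $Z\in\T$ and $m\geq1$.
\begin{enumerate}
\item Assume $eu^m=0$, and let $\Theta$ be an infinite set of points of $\Spec R$. For every $j\colon Z\to X$, the morphism $ej$ factors through a finite direct sum of fibres $X_s$ with $s\in\Theta$.
\item If $eu^m\in I$, then $e\Psi(Z)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume $eu^m=0$. Then $e$ factors through a morphism $X\otimes_RR/u^m\to X$. By adjunction this corresponds to a morphism $X\to\DD(R/u^m)\otimes X$ in $\D(\A\otimes R)$, where $\DD=\Hom_k(-,k)$. We have $\DD(R/u^m)\cong R/u^m$, and $u^m\otimes1$ is injective on $H^1(C)$. So this morphism lifts to some $\gamma\colon X\to R\otimes X$ in $\D(\A\otimes R)$. Consequently
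\[e=(\ell\otimes1)\gamma\quad\text{for a linear form }\ell\colon R\to k.\]

As $Z$ is compact, $\gamma j$ lies in $R_0\otimes\Hom(Z,X)$ for a finite-dimensional subspace $R_0\subseteq R$. On $R_0$, the form $\ell$ is a linear combination of evaluations $\mathrm{ev}_s$ with $s\in\Theta$. The morphism $(\mathrm{ev}_s\otimes1)\gamma$ vanishes when precomposed with $x-s$, so it factors through $X_s$. This proves (1).

Now let $w\in\Psi(Z)$, say $u^rw=0$. If $eu^m=0$, then $\gamma w\in R\otimes\Hom(Z,X[1])$ is killed by $u^r\otimes1$. So $\gamma w=0$ and $ew=0$. Suppose only that $eu^m\in I$. The connecting morphism $\cone(u^{r+m})\to X[1]$ belongs to $\Psi(\cone(u^{r+m}))$, so it is killed by $eu^m$. This means that $eu^m=e'u^{r+m}$ for some $e'\in E$. The case already treated applies to $e-e'u^r$ and gives $ew=e'u^rw=0$.
\end{proof}

Call a square matrix $\phi$ over $\Lambda$ \emph{admissible} if it is upper triangular and its diagonal entries are powers of $u$. For such a matrix of size $n$, choose a triangle
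\[X^n\xrightarrow{\ \phi\ }X^n\xrightarrow{\ \pi\ }Y_\phi\xrightarrow{\ \partial\ }X^n[1],\]
and put $M_\phi\coloneqq T^n/T^n\phi$, where $T^n$ consists of rows. The object $Y_\phi$ is an iterated self-extension of $\cone(u)=X_c$. We define $\C_c$ to consist of the direct summands of the objects $Y_\phi$.

By \eqref{Ore}, $u$ acts locally nilpotently on each $\Lambda/\Lambda u^m$, hence on $\Lambda^n/\Lambda^n\phi$. The same holds on the other side. Thus there are matrices $\psi,\psi'$ over $\Lambda$ with
\begin{equation}\label{Divisor}
\psi\phi=u^m\cdot 1_n=\phi\psi'\quad\text{for some }m.
\end{equation}
It follows that $M_\phi$ is finite dimensional, that $u$ is nilpotent on it, and that $0\to T^n\xrightarrow{\cdot\phi}T^n\to M_\phi\to0$ is exact. It also follows that $\pi u^m=0$ and that the components of $\partial$ lie in $\Psi(Y_\phi)$.

\begin{lemma}\label{Cokernel}
The map $\lambda\mapsto\lambda\partial$ induces an isomorphism $M_\phi\cong\Psi(Y_\phi)$.
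\end{lemma}

\begin{proof}
The defining triangle gives an exact sequence
\[0\longrightarrow E^n/E^n\phi\xrightarrow{\ \partial^*\ }\Hom(Y_\phi,X[1])\xrightarrow{\ \pi^*\ }(E^1)^n,\]
where $E^n$ denotes rows of length $n$ over $E$. By Lemma~\ref{Ring}(3), $\pi^*$ vanishes on $\Psi(Y_\phi)$. So $\Psi(Y_\phi)$ is the $u$-power torsion of $E^n/E^n\phi$, or equally of its localisation $E_c^n/E_c^n\phi$. It suffices to show that $\Lambda^n\to E_c^n/E_c^n\phi$ is surjective with kernel $I^n+\Lambda^n\phi$.

Take $m$ as in \eqref{Divisor}. By Lemma~\ref{Ring}(2), the map is surjective and kills $I^n$. Suppose that $\lambda=e\phi$ with $\lambda\in\Lambda^n$ and $e\in E_c^n$. By \eqref{Ore}, the entries of $u^{m'}\phi$ lie in $\Lambda u^m$ for some $m'$. Write $e=\lambda'+e'u^{m'}$ with $\lambda'\in\Lambda^n$. Then $\lambda-\lambda'\phi\in E_c^nu^m$. By Lemma~\ref{Ring}(2) again, $\lambda-\lambda'\phi$ lies in $I^n+\Lambda^nu^m\subseteq I^n+\Lambda^n\phi$.
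\end{proof}

\begin{lemma}\label{Dense}
Let $M$ be a finite-dimensional $T$-module of projective dimension at most one on which $u$ is nilpotent. Then $M$ is a direct summand of some $M_\phi$.
\end{lemma}

\begin{proof}
Choose an epimorphism $N_1\coloneqq(T/Tu^m)^n\to M$ and an exact sequence $0\to T^{n'}\to Q\to M\to0$ with $Q$ finitely generated projective. Since $T$ has no non-zero finite-dimensional submodule, $\Ext^1_T(M,T)$ embeds into $\Ext^1_T(N_1,T)=(T/u^mT)^n$. So it is killed by right multiplication with some $u^{m'}$. Hence right multiplication with $u^{m'}$ on $T^{n'}$ extends to a map $Q\to T^{n'}$. The kernel of this map embeds into $M$ and therefore vanishes. We obtain an exact sequence
\[0\longrightarrow M\longrightarrow N_2\coloneqq(T/Tu^{m'})^{n'}\longrightarrow N_3\coloneqq T^{n'}/Q\longrightarrow0.\]
As $N_3$ has projective dimension at most one, this is the pushout of some sequence $0\to N_1\to N\to N_3\to0$ along $N_1\to M$. The pushout square gives an exact sequence $0\to N_1\to N\oplus M\to N_2\to0$. By the horseshoe lemma, $N\oplus M$ is presented by an admissible matrix.
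\end{proof}

\begin{proof}[Proof of Theorem~\ref{Realisation}]
It remains to check properties (1)--(3).

(1) A homomorphism $M_\phi\to\Psi(Z)$ is a column $w\in\Psi(Z)^n$ with $\phi w=0$. Then $w=\partial f$ for some $f\colon Z\to Y_\phi$, and $\Psi(f)$ is the given homomorphism. So $\Psi$ is full on $\C_c$.

Next we show that $\Psi(Z)\neq0$ for every indecomposable summand $Z$ of $Y_\phi$. Let $\iota\colon Z\to Y_\phi$ and $q\colon Y_\phi\to Z$ satisfy $q\iota=1$, and suppose that $\Psi(Z)=0$. Then $\partial\iota=0$, so $\iota=\pi j$ for some $j\colon Z\to X^n$. The matrix $e\coloneqq jq\pi$ over $E$ satisfies $eu^m=0$ and $ej=j$. Since $X$ is moving, the set $\Theta$ of points $s$ for which $Z$ is not a summand of $X_s$ is infinite. By Lemma~\ref{Small}(1), $1_Z=q\pi ej$ factors through a finite sum of fibres over $\Theta$. This contradicts the Krull--Schmidt theorem.

Thus the kernel of $\Psi$ on $\C_c$ lies in the radical, and, being full, $\Psi$ reflects isomorphisms on $\C_c$. Idempotents lift along the surjection of finite-dimensional algebras $\End(Y_\phi)\to\End(M_\phi)^{op}$. Hence the essential image consists of the summands of the modules $M_\phi$, and Lemma~\ref{Dense} completes the proof of (1).

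(2) The free resolution of $M_\phi$ identifies $\Ext^1_T(M_\phi,\Psi Z)$ with $\Psi(Z)^n/\phi\Psi(Z)^n$. Define
\[\rho(w)\coloneqq\pi w\in\EE(Z,Y_\phi).\]
This is well defined because $\pi\phi=0$, and it is natural in $Z$. For $\phi=(u)$, the class $\rho(\partial)=\pi\partial$ is up to sign that of $X_c\to X\otimes_RR/u^2\to X_c$.

To prove naturality in the other variable, let $f\colon Y_\phi\to Y_{\phi'}$ be a morphism. By Lemma~\ref{Cokernel}, $\partial'f=\alpha\partial$ for a matrix $\alpha$ over $\Lambda$. Completing this square to a morphism of triangles, we get a matrix $\beta$ over $E$ with
\[\beta\phi=\phi'\alpha\qquad\text{and}\qquad\pi'\beta=f\pi.\]
Since $\phi'\alpha\partial=0$, Lemma~\ref{Cokernel} also gives a matrix $\beta_0$ over $\Lambda$ with $\beta_0\phi\equiv\phi'\alpha$ modulo $I$. The pair $(\alpha,\beta_0)$ lifts $\Psi(f)$ to the free resolutions, so the induced map on $\Ext^1$ is $w\mapsto\beta_0w$. By \eqref{Divisor}, the matrix $(\beta-\beta_0)u^m=(\beta-\beta_0)\phi\psi'$ has entries in $I$. Lemma~\ref{Small}(2) now yields
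\[f\rho(w)=\pi'\beta w=\pi'\beta_0w=\rho(\beta_0w).\]
So $\rho$ is natural on the objects $Y_\phi$, and it extends uniquely to their summands.

(3) After adding complements and using the Krull--Schmidt theorem, we may assume that $Y=Y_\phi$ and $Z=Y_{\phi'}$. Represent $\eta$ by $w=\theta\partial'$, where $\theta$ is a matrix over $\Lambda$, and put
\[\Phi\coloneqq\begin{pmatrix}\phi&\theta\\0&\phi'\end{pmatrix}.\]
This matrix is admissible, and $M_\Phi$ is the middle term of $\pm\eta$. Representing the blocks by chain maps and taking mapping cones shows that $Y_\Phi$ is the middle term of $\pm\pi\theta\partial'=\pm\rho(\eta)$. Signs do not affect middle terms, so we conclude by Lemma~\ref{Cokernel}.
\end{proof}

\section{Explicit Construction of Wild Families}

We keep the setting of Theorem~\ref{Realisation}. The ring $T$ is noetherian; let $\nn$ be its largest nilpotent ideal. We first describe $T$ near a general point $c$.

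Every subquotient of the bimodule $T$ is a finitely generated module over some $P/t^r$. So its left and right $u$-adic completions coincide. In particular
\[\widehat T\coloneqq\varprojlim T/Tu^mT=\widehat R_c\otimes_RT=T\otimes_R\widehat R_c\]
is a noetherian ring, flat over $T$ on both sides. The finite-dimensional $\widehat T$-modules are the finite-dimensional $T$-modules on which $u$ is nilpotent. By flatness, their $\Ext$ groups agree over the two rings, and a finite-dimensional module of projective dimension at most one over $\widehat T$ has flat, hence projective, dimension at most one over $T$.

\begin{lemma}\label{Local}
For almost all $c$, the ring $\widehat T$ is Morita equivalent to a $k$-algebra $\Gamma$ with a nilpotent ideal $\rr$ such that
\begin{enumerate}
\item $B\coloneqq\Gamma/\rr$ is a finite product of copies of $k[[z]]$;
\item each $\rr^j/\rr^{j+1}$ is finitely generated projective over $B$ on both sides;
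\item $\rr=0$ if and only if $\nn=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The algebra $\overline T\coloneqq T/\nn$ is semiprime. Being finite over $R$, it is affine of Gelfand--Kirillov dimension at most one. By \cite{SSW85}, such an algebra is a finite module over its centre, which is therefore a reduced affine algebra of dimension at most one. Away from finitely many maximal ideals, the centre is smooth of dimension one and $\overline T$ is Azumaya over it. Only finitely many simple modules lie over the exceptional ideals, and we exclude the eigenvalues of $x$ on them. We also exclude the finitely many $c$ for which some $\nn^j/\nn^{j+1}$ has $u$-torsion on one of the two sides.

For the remaining $c$, consider the simple modules on which $u$ is nilpotent. They are quotients of $T/Tu$, so they are finite in number. The powers of the intersection of their annihilators in $\overline T$ are cofinal with the ideals $\overline Tu^m\overline T$. Hence $\widehat T/\widehat\nn$ is a finite product of Azumaya algebras over $k[[z]]$, that is, of matrix rings.

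Lift one primitive idempotent from each factor to orthogonal idempotents of $\widehat T$. Their sum $e$ is a full idempotent. Put $\Gamma\coloneqq e\widehat Te$ and $\rr\coloneqq e\widehat\nn e$; then (1) holds. The layers $\widehat\nn^j/\widehat\nn^{j+1}$ are the completions of $\nn^j/\nn^{j+1}$, so they have no non-zero finite-dimensional submodule on either side. The same is then true of $\rr^j/\rr^{j+1}$, which gives (2). Finally (3) holds because $\nn$ is torsion-free over $R$.
\end{proof}

The next construction uses the elements $z^r\in k[z]/z^{2r+1}$, which are familiar from Birkhoff's problem on subgroups of abelian groups \cite{Bir35}, and the standard wildness of the star with five arms.

\begin{prop}\label{Wild}
Let $\E$ be a constructible subcategory, and let $X$ be a family in $\E$ as in Theorem~\ref{Realisation}. If $\nn\neq0$, then condition \textup{(iv)} of Theorem~\ref{Main} holds.
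\end{prop}

\begin{proof}
Fix $c$ and $\Gamma$ as in Lemma~\ref{Local}. Let $e_i\in\Gamma$ be orthogonal idempotents lifting the primitive idempotents of $B$. Choose $z=\sum z_i$, where $z_i\in e_i\Gamma e_i$ lifts the variable of the $i$-th factor. Put $N\coloneqq\rr/\rr^2\neq0$. The left $B$-modules $N/Nz^m$ are finite dimensional and non-zero for $m\geq1$. So we can choose an integer $\ell\geq10$, indices $i,j$ (possibly equal) and $\varepsilon\in e_i\rr e_j$ such that
\[z^\ell N\subseteq Nz^5\qquad\text{and}\qquad\varepsilon\notin zN+Nz\ \text{ in }N.\]

\textbf{Step 1: the modules.} Let $U=(\alpha_r\colon U_*\to U_r)_{0\leq r\leq4}$ be a finite-dimensional representation of the star with five arms. Let $M=M(U)$ be the quotient of $(\Gamma e_i\otimes U_*)\oplus\bigoplus_r(\Gamma e_j\otimes U_r)$ by the relations
\[z^{2r+1}w=0\quad(w\in U_r),\qquad z^\ell v=\sum_{r=0}^4\varepsilon z^r\alpha_r(v)\quad(v\in U_*).\]
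By Lemma~\ref{Local}(2), right multiplication with $z$ is injective on $\Gamma$ and on $B$, with finite-dimensional cokernel. The presentation is triangular with powers of $z$ on the diagonal. Hence $M$ is finite dimensional of projective dimension at most one, and $\Tor_1^\Gamma(B,M)=0$. The latter implies $\rr M/\rr^2M\cong N\otimes_B\overline M$, where
\[\overline M\coloneqq M/\rr M=(Be_i/z^\ell\otimes U_*)\oplus\bigoplus_{r=0}^4(Be_j/z^{2r+1}\otimes U_r).\]

\textbf{Step 2: recovering $U$.} Let $f\colon M\to M'=M(U')$ be a homomorphism. Reducing the diagonal blocks of $\overline f\colon\overline M\to\overline{M'}$ modulo $z$ gives linear maps $f_*\colon U_*\to U'_*$ and $f_r\colon U_r\to U'_r$. The six cyclic $B$-modules above are indecomposable and pairwise non-isomorphic. So this assignment respects composition, and an endomorphism $f$ is invertible as soon as $f_*$ and all $f_r$ are.

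We claim that $f_r\alpha_r=\alpha'_rf_*$. For $v\in U_*$ write $f(v)=\sum_mz^mv_m+w+y$. Here $v_m\in U'_*$ with $v_0=f_*(v)$, the element $w$ is a $k[z]$-linear combination of elements of the $U'_q$, and $y\in\rr M'$. Multiplying with $z^\ell$ gives
\[\sum_q\varepsilon z^qf(\alpha_qv)=\sum_{m,q}z^m\varepsilon z^q\alpha'_q(v_m)+z^\ell y.\]
Map this equation to $N\otimes_B\overline{M'}$, project to the summand with index $r$, and pass to the quotient
\[\bigl(Ne_j/(zNe_jz^r+Ne_jz^{r+1})\bigr)\otimes U'_r.\]
On the right only $\varepsilon z^r\otimes\alpha'_rf_*(v)$ survives, by the choice of $\ell$. On the left, the $r$-component of $z^q\overline f(\alpha_qv)$ is divisible by $z^q$. If $q<r$ it is even divisible by $z^{2r-q}$, since $\overline f(\alpha_qv)$ is killed by $z^{2q+1}$. So only $\varepsilon z^r\otimes f_r\alpha_r(v)$ survives. The class of $\varepsilon z^r$ is non-zero, by the choice of $\varepsilon$ and because right multiplication with $z$ is injective on $N$. The claim follows.

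Consequently $M(U)\cong M(U')$ implies $U\cong U'$. If $U$ is indecomposable, an idempotent $f$ of $M(U)$ induces $0$ or $1$ on $U$. Then $1-f$ or $f$ is invertible, so $M(U)$ is indecomposable.

\textbf{Step 3: transport to $\E$.} To a finite-dimensional $k\langle a,b\rangle$-module $V$ attach the representation $U_V$ with $U_*=V\oplus V$, $U_r=V$ and
\[\alpha_0=(1,0),\quad\alpha_1=(0,1),\quad\alpha_2=(1,1),\quad\alpha_3=(1,a),\quad\alpha_4=(1,b).\]
This functor is fully faithful. Put $M_1\coloneqq(\Gamma e_i/\Gamma e_iz^\ell)^2$ and $M_2\coloneqq\bigoplus_r\Gamma e_j/\Gamma e_jz^{2r+1}$. The defining relations exhibit $M(U_V)$ as the middle term of a class
\[\eta_0\otimes1+\eta_1\otimes a+\eta_2\otimes b\in\Ext^1_\Gamma(M_1\otimes V,M_2\otimes V),\]
where $\eta_0,\eta_1,\eta_2\in\Ext^1_\Gamma(M_1,M_2)$ do not depend on $V$.

Regard these modules as $T$-modules through the Morita equivalence. By Theorem~\ref{Realisation}(1), there are $Y,Z\in\C_c\subseteq\E$ with $\Psi Y\cong M_1$ and $\Psi Z\cong M_2$. Put $\delta_q\coloneqq\rho(\eta_q)$. By parts (2) and (3) of that theorem, $W_V\in\C_c$ and $\Psi(W_V)\cong M(U_{\DD V})$, where $a$ and $b$ act on $\DD V$ by their transposes. Since $\Psi$ kills no non-zero object of $\C_c$, condition (iv) follows from Step 2.
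\end{proof}

\section{Proof of Theorem~\ref{Main}}\label{Tame}

In this section $\E$ is a constructible subcategory for which condition (iv) fails. For an indecomposable $Y\in\E$, let $\soc\EE(Y,Y)$ be the space of classes $\xi$ with $r\xi=0$ for all $r\in\rad\End(Y)$.

\begin{prop}\label{Tubes}
Let $X$ and $Z$ be families in $\E$ over a smooth curve $S$, where $X$ is moving with indecomposable fibres, and let $G\in\T$. To almost every $s\in S$ one can attach pairwise non-isomorphic indecomposable objects $J_1,J_2,\ldots$ of $\E$ and non-zero classes $\xi_m\in\soc\EE(J_m,J_m)$ with middle term $J_{m-1}\oplus J_{m+1}$, where $J_0=0$, such that:
\begin{enumerate}
\item $X_s\cong J_n$ for some $n$, and $J_1$ is a summand of a self-extension of $X_s$;
\item $\xi_np=0$ for every morphism $p\colon Z_s\to X_s$ which is not a retraction;
\item $\hom(G,J_m)=m\cdot\hom(G,J_1)$ for all $m$;
\item if $n=1$, the image of $\kappa_s$ is contained in $k\xi_1$;
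\item any given object occurs among the $J_m$ for only finitely many $s$.
\end{enumerate}
\end{prop}

\begin{proof}
After shrinking $S$, write $Z$ as the sum of a moving family $Z'$ and a constant family with fibre $Z''$, as in Lemma~\ref{Constant}. We may also assume that $S$ is finite \'etale over an open subset $\Spec R$ of the affine line. Restriction of scalars turns $X\oplus Z'$ into a moving family in $\E$ over $\Spec R$, whose fibre at $c$ is the sum of the $X_s\oplus Z'_s$ with $s$ above $c$. We apply Theorem~\ref{Realisation} to this family. By Proposition~\ref{Wild} we have $\nn=0$. Thus, for almost all $c$, the ring $\widehat T$ is Morita equivalent to a product of copies of $k[[z]]$, and $\Psi=\Psi_c$ vanishes on $Z''$, $G$ and $G[1]$.

Let $s$ lie above such a point $c$. Every finite-dimensional $\widehat T$-module has projective dimension at most one, so it comes from an object of $\C_c$, unique up to isomorphism. The module $\Psi(X_s)$ is indecomposable. It therefore corresponds to $N_n$ over one of the factors, where $N_m\coloneqq k[[z]]/z^m$. Let $J_m\in\C_c$ correspond to $N_m$ over the same factor. Put $\xi_m\coloneqq\rho(\eta_m)$, where $\eta_m$ is the almost split sequence
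\[0\longrightarrow N_m\longrightarrow N_{m-1}\oplus N_{m+1}\longrightarrow N_m\longrightarrow0.\]
The middle term of $\xi_m$ is $J_{m-1}\oplus J_{m+1}$, so $\xi_m\neq0$. Nilpotent endomorphisms of $N_m$ annihilate $\eta_m$, so $\xi_m$ lies in the socle by naturality of $\rho$.

Property (1) holds because $N_1\oplus N_{2n-1}$ is a self-extension of $N_n$. For (2), the component $Z''\to X_s$ of $p$ annihilates $\xi_n$ since $\Psi(Z'')=0$. The component $p'\colon Z'_s\to X_s$ is a morphism of $\C_c$ and not a retraction. So $\Psi(p')$ is not a section, and $\xi_np'=\rho(\Psi(p')_*\eta_n)=0$.

In the same way, $\xi_m$ is annihilated by all morphisms from $G$ or $G[1]$. The long exact sequence gives $\hom(G,J_{m-1})+\hom(G,J_{m+1})=2\hom(G,J_m)$, whence (3). Since $S\to\Spec R$ is \'etale, the image of $\kappa_s$ is spanned by a component of the class in Theorem~\ref{Realisation}(2). So it lies in the image of $\rho$, and (4) follows from $\Ext^1(N_1,N_1)=k\eta_1$. Finally, (5) holds because a given object is killed by $\Psi_c$ for almost all $c$.
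\end{proof}

The next statement no longer refers to a parametrisation.

\begin{prop}\label{Socle}
Let $\B\subseteq\E$ be bounded. Almost all indecomposable $Y\in\B$ satisfy the following conditions.
\begin{enumerate}
\item $\EE(Y,Y)\neq0$.
\item For all $W_1,W_2\in\B$ and non-zero $\delta_i\in\EE(Y,W_i)$, there are morphisms $r_i\colon W_i\to Y$ with $r_1\delta_1=r_2\delta_2\neq0$.
\end{enumerate}
In particular, $\soc\EE(Y,Y)$ is one dimensional for almost all indecomposable $Y\in\B$.
\end{prop}

\begin{proof}
By Lemma~\ref{Bounded} and the constructibility of $\E$, we may enlarge $\B$ to the class of all fibres of finitely many families in $\E$. By Remark~\ref{Constructible}, the tuples $(Y,W_1,W_2,\delta_1,\delta_2)$ are parametrised by finitely many varieties, and those with $Y$ indecomposable which violate (2) form constructible subsets. Suppose that infinitely many non-isomorphic $Y$ occur in such tuples. Then Lemma~\ref{Slices} provides a smooth curve $S$ of violating tuples along which $Y$ is moving. Over $S$ we have triangles of families
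\[W_i\longrightarrow Z_i\xrightarrow{\ p_i\ }Y\xrightarrow{\ \delta_i\ }W_i[1],\]
and no fibre of $p_i$ is a retraction. Apply Proposition~\ref{Tubes} to $Y$ and $Z_1\oplus Z_2$. At a general point we get a non-zero class $\xi\in\EE(Y_s,Y_s)$ which is annihilated by the fibres of $p_1$ and $p_2$. So $\xi$ factors through the fibres of both $\delta_1$ and $\delta_2$, a contradiction.

If (1) failed infinitely often, we would likewise find a moving family of indecomposable objects without self-extensions over a curve, again contradicting Proposition~\ref{Tubes}. For the last assertion, take $W_1=W_2=Y$ and $\delta_1,\delta_2$ in the socle, so that $r_i\delta_i\in k\delta_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
By Corollary~\ref{Easy}, it is enough to derive a contradiction from the assumption that (ii) holds and (iv) fails. Consider the pairs $(X,G)$, where $X$ is a family over a surface $S$ as in (ii) and $G\in\T$ is such that $\hom(G,X_s)$ has a constant value $v>0$. Such pairs exist: take for $G$ a suitable shift of a representable module and shrink $S$. Choose a pair with $v$ minimal. By Proposition~\ref{Separable}, we may assume that $S$ is smooth and that all $\kappa_s$ are injective.

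Let $\B$ be the class of indecomposable summands $Y$ of self-extensions of fibres of $X$ such that $0<\hom(G,Y)<v$. It is bounded. Cover it by finitely many families, and apply Lemma~\ref{Slices} to the loci where the fibre is an indecomposable object of $\E$ with $0<\hom(G,-)<v$. By minimality of $v$, the resulting varieties $S_j$ have dimension at most one. Let $Y^{(j)}$ be the family over $S_j$.

Consider the pairs $(s,s')\in S\times S_j$ such that, for $Y=Y^{(j)}_{s'}$, the space $\soc\EE(Y,Y)$ is one dimensional and $X_s$ is a summand of the middle term of its non-zero elements. They form a constructible set. This set has finite fibres over $S_j$, because the middle term is determined by $Y$ and $X$ is moving. So its image in $S$ has dimension at most one. After shrinking $S$, we may assume that there are no such pairs, for any $j$. Using Proposition~\ref{Socle}, we may also assume that every $\soc\EE(X_s,X_s)$ is one dimensional, and that $S$ has \'etale coordinates $x,y$.

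Apply Proposition~\ref{Tubes} to the restriction of $X$ to a component of a level curve of $y$. We claim that $n=1$ at almost all points $s$ of this curve. Indeed, if $n\geq2$, then $J_{n-1}$ is a summand of the middle term of $\xi_n$, and $\hom(G,J_{n-1})=(n-1)v/n$. Thus $J_{n-1}\in\B$. By Propositions~\ref{Tubes}(5) and~\ref{Socle}, the space $\soc\EE(J_{n-1},J_{n-1})$ is one dimensional for almost all such $s$. It is then spanned by $\xi_{n-1}$, whose middle term has the summand $J_n\cong X_s$. We have excluded this, so the claim holds.

By Proposition~\ref{Tubes}(4), the constructible set
\[\{s\in S\colon\kappa_s(\partial/\partial x)\in\soc\EE(X_s,X_s)\}\]
contains almost all points of every level curve of $y$. Hence it contains a dense open subset of $S$. The same holds with $x$ and $y$ interchanged. At a point of both open sets, $\kappa_s$ maps a two-dimensional space injectively into the line $\soc\EE(X_s,X_s)$. This is the desired contradiction.
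\end{proof}

\section{Auslander--Reiten Quivers}

We use the following facts on an extriangulated Krull--Schmidt category with almost-split conflations, see \cite{INP24} and \cite[Sec.~3]{MP25}. For a non-projective indecomposable $Y$, the almost-split class in $\EE(Y,\tau Y)$ is annihilated by all non-retractions to $Y$ and by all non-sections from $\tau Y$. Each end term determines the conflation up to isomorphism. An indecomposable $W$ is a summand of the middle term if and only if there is an irreducible morphism $W\to Y$, if and only if there is an irreducible morphism $\tau Y\to W$.

\begin{proof}[Proof of Theorem~\ref{TubeTheorem}]
Since $\E$ is tame, the results of Section~\ref{Tame} apply. We first show that $\tau Y\cong Y$ for almost all indecomposable $Y$ in a bounded class $\B$. Apply Proposition~\ref{Socle} to the bounded class $\B\cup\tau\B$. By its first part, almost all $Y$ are non-projective. By its second part, for almost all $Y$ there is $r\colon\tau Y\to Y$ which does not annihilate the almost-split class. Then $r$ is a section, hence an isomorphism.

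By Lemmas~\ref{Bounded} and~\ref{Slices} and Theorem~\ref{Main}, it now suffices to consider the fibres of a moving family $X$ of indecomposable objects of $\E$ over a smooth curve. Attach $J_m$ and $\xi_m$ to almost every $s$ as in Proposition~\ref{Tubes}. By parts (1) and (5) of that proposition, the objects $J_1$ form a bounded class and each of them occurs for finitely many $s$. So $\tau J_1\cong J_1$ for almost all $s$. Fix such a point. We show by induction on $m$ that $\tau J_m\cong J_m$ and that $\xi_m$ is almost split.

Assume that $\tau J_m\cong J_m$, and let $\delta\in\EE(J_m,J_m)$ be almost split. The deflation of $\xi_m$ is not a retraction, so it annihilates $\delta$. Hence $\delta=r\xi_m$ for some $r\in\End(J_m)$. As $\xi_m$ lies in the socle, $\delta$ is a non-zero multiple of $\xi_m$, so $\xi_m$ is almost split. In particular there is an irreducible morphism $J_m\to J_{m+1}$. The object $J_{m+1}$ is not projective, since $\xi_{m+1}\neq0$. So there is an irreducible morphism $\tau J_{m+1}\to J_m$, and $\tau J_{m+1}$ is a summand of $J_{m-1}\oplus J_{m+1}$. It cannot be $J_{m-1}$, which is zero or isomorphic to $\tau J_{m-1}$. Thus $\tau J_{m+1}\cong J_{m+1}$.

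Therefore the $J_m$ form a homogeneous tube, and it contains $X_s$.
\end{proof}

\begin{coro}\label{Serre}
If $\T$ is tame and has a Serre functor, then almost all indecomposable objects in any bounded class lie in homogeneous tubes.
\end{coro}

\begin{proof}
If $\mathbb{S}$ is the Serre functor, then $\T$ has Auslander--Reiten triangles with $\tau=\mathbb{S}[-1]$ by \cite{RVdB02}. The functor $\mathbb{S}$ is exact by \cite{BK89}, so it preserves bounded classes.
\end{proof}

\section{Examples}\label{Examples}

\begin{ex}
Let $A$ be a dg algebra with $\dim_kH^i(A)<\infty$ for all $i$, for instance any proper dg algebra. Then $\per(A)$ is either tame or wild. The same holds for every Hom-finite, idempotent complete cluster category. Such categories need not contain a silting object or carry a bounded $t$-structure.
\end{ex}

\begin{ex}
Let $\mathcal O$ be a complete local Gorenstein $k$-algebra with residue field $k$ and an isolated singularity, of any dimension. Its singularity category is equivalent to the stable category $\underline{\mathrm{CM}}(\mathcal O)$ of maximal Cohen--Macaulay modules \cite{Buc21}. This category is algebraic, Hom-finite and Krull--Schmidt, and it has a Serre functor, see \cite{Buc21,Yos90}. So it is either tame or wild, and Corollary~\ref{Serre} applies.

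Here a class of modules without free summands is bounded if and only if their numbers of generators are bounded. In one direction, the number of generators of such a module $M$ is $\hom(M,k)$, computed in the singularity category. In the other, there is a system of parameters $\mathbf x$ annihilating all morphisms of $\underline{\mathrm{CM}}(\mathcal O)$ by \cite[Ch.~6]{Yos90}. The Koszul complex then shows that, in the singularity category, $M$ is a summand of $M/\mathbf xM$. The latter is an iterated extension of copies of $k$, whose number is bounded in terms of the number of generators of $M$.
\end{ex}

\begin{ex}
Let $\mathbb X$ be a projective scheme over $k$ and $\T=\D^b(\coh\mathbb X)$. A family over $S$ gives a bounded complex of coherent sheaves on $\mathbb X\times S$ with the same fibres. By generic flatness, the coherent sheaves and the vector bundles form constructible subcategories. So each of these three categories is either tame or wild.
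\end{ex}

\begin{ex}
We compute the ring $T$ for three families in $\D^b(\coh\mathbb P^2)$ over $R=k[x]$. Let $y,z$ be coordinates on an affine chart, and consider the $R[y,z]$-modules
\[R[y,z]/(y,z-x),\qquad R[y,z]/(y,(z-x)^2),\qquad R[y,z]/(y^2,z-x).\]
They describe a point moving on a line and its thickenings along and across the line. In each case $E$ is the ring of $k[y,z]$-linear endomorphisms and $t$ is nilpotent on it, so $T=E$. We obtain $k[z]$, $M_2(k[z])$ and $k[y,z]/(y^2)$, respectively. The transversal thickening is the one that detects wildness.
\end{ex}

\section{Final Remarks}

Families, and hence our definitions of tame and wild, depend on the dg category $\A$. Condition (iv) of Theorem~\ref{Main} only involves $\EE$ and the conflations. We therefore obtain the following.

\begin{coro}
Whether a constructible subcategory is tame or wild depends only on its structure as a $k$-linear extriangulated category. In particular, the representation type of $\T$ does not depend on the dg enhancement.
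\end{coro}

\begin{rema}
Our definition of tameness allows arbitrary parameter curves, and in this generality it has to. The derived category of an elliptic curve is tame by Atiyah's classification \cite{Ati57}, but its line bundles of degree zero are not covered by finitely many families over rational curves. For modules over a finite-dimensional algebra, condition (iv) gives wildness in the classical sense, and the two notions of tameness agree by Drozd's theorem. Our argument does not reprove the rationality of the parameter curves in that case, and we do not prove it for extended hearts.
\end{rema}

\begin{rema}
For modules over a finite-dimensional algebra, the conclusion of Theorem~\ref{TubeTheorem} characterises tameness \cite{ZX14,CCWX26}. We have not addressed whether this converse holds for extended hearts.
\end{rema}

\end{document}
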